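\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbf F}
\newcommand{\Nat}{\mathbf N}
\newcommand{\En}{\mathcal E}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Es}{\mathsf E}
\newcommand{\Zs}{\mathsf Z}
\newcommand{\ds}{\mathsf d}
\newcommand{\ii}{\mathrm i}

\title{Interpolating between the hyperfinite factor and the free group factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct II$_1$--factors $\Nc_s$, $0<s<\infty$, of $1$--bounded entropy $s$, which satisfy
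$(\Nc_s)_\gamma\cong\Nc_{s/\gamma^2}$ and $\Nc_s*\Nc_{s'}\cong L(\F_2)$.
They are mutually nonisomorphic, nonamenable, freely complemented subfactors of $L(\F_2)$ with trivial fundamental group, and none of them is a free group factor.
The same method gives a group with vanishing first $\ell^2$--Betti number whose von Neumann algebra is $L(\F_2)$.
\end{abstract}

\maketitle

\section*{Introduction}

The interpolated free group factors $L(\F_r)$, $1<r\le\infty$, of Dykema \cite{D} and R\u adulescu \cite{R} obey
\begin{equation}\label{eq:old}
L(\F_r)*L(\F_{r'})\cong L(\F_{r+r'}),\qquad
L(\F_r)_\gamma\cong L(\F_{1+(r-1)/\gamma^2}),
\end{equation}
where $M_\gamma$ denotes the amplification of $M$ by $\gamma$.
Dykema also proved that $R*R\cong L(\F_2)$, so that the hyperfinite II$_1$--factor $R$ plays the role of $r=1$.
Both authors deduced that the factors with $r<\infty$ are either all isomorphic or all distinct.
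This was decided in 2026 by OpenAI \cite{O}:
\begin{equation}\label{eq:O}
L(\F_r)\cong L(\F_\infty)\qquad(1<r\le\infty).
\end{equation}
Shlyakhtenko \cite{S2} has since proved C$^*$--algebraic versions of \eqref{eq:O}.
The scale \eqref{eq:old} thus collapses to the two points $R$ and $L(\F_2)$.
To our knowledge, no other II$_1$--factor was known to embed in $L(\F_2)$, and an analogue of the Nielsen--Schreier theorem would assert that there is none.

We show that a continuum lies between these two points.
Let $h$ be the $1$--bounded entropy of Jung and Hayes \cite{J,H}.
We construct II$_1$--factors $\Nc_s$, $0\le s\le\infty$, with $\Nc_0=R$ and $\Nc_\infty=L(\F_2)$, such that
\begin{align}
\Nc_s*\Nc_{s'}&\cong L(\F_2) &&(0\le s,s'\le\infty),\label{eq:add}\\
(\Nc_s)_\gamma&\cong\Nc_{s/\gamma^2} &&(0\le s\le\infty,\ 0<\gamma<\infty),\label{eq:comp}\\
h(\Nc_s)&=s &&(0\le s\le\infty).\label{eq:ent}
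\end{align}
So \eqref{eq:old} has a nondegenerate extension at $r=1$, and in the new family it is the second alternative that holds: the factors are all distinct.
In particular, the Nielsen--Schreier theorem fails for $L(\F_2)$, even for freely complemented subfactors.
Formula \eqref{eq:ent} also answers the question, recorded in \cite[\S1.1]{HJK}, of whether $0<h(M)<\infty$ is possible.
Finally, we find a group $\Gamma'$ with $L(\Gamma')\cong L(\F_2)$ and $b_1^{(2)}(\Gamma')=0$.
This answers negatively the question in \cite[\S1]{S2} of whether the vanishing of $b_1^{(2)}$ depends only on the group von Neumann algebra.

Our starting point is the mechanism of \cite{O}, by which a free generator $y$ is approximated by a long word $w_y$ in small perturbations of the other generators.
The form of the flow that does this, the idea of driving it by a small cocycle, and the substitution $y\mapsto yw_y$ are all taken from there.
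Related limiting arguments appear in \cite{S1}, and trace preserving polynomial flows go back to Voiculescu \cite{V2}.
What we add is a quantitative and equivariant version.
With words of length $m$ we replace almost half of the generators at once, at an $L^2$--cost of order $m^{-1/2}$.
When this is repeated, the number of generators (counted relative to $R$) is nearly halved at each stage, while the logarithm of the word length roughly doubles.
The product of these two quantities bounds the entropy, and it stays bounded.
A second estimate, on the derivative of the flow, shows that the discarded generators form a free complement.

There are five sections.
In \S1 we quote results on entropy and compressions;
in \S2 we construct the flow and prove the two estimates;
in \S3 we make them equivariant;
in \S4 we define $\Nc_s$ and prove \eqref{eq:comp} and \eqref{eq:ent};
in \S5 we prove \eqref{eq:add} and construct $\Gamma'$.
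The isomorphism \eqref{eq:O} is used only to pass from $L(\F_\infty)$ to finite rank.

\section{Entropy and compressions}

All von Neumann algebras carry a faithful normal tracial state $\tau$, which all embeddings and automorphisms preserve.

Let $x$ and $y$ be finite tuples of unitaries in $M$.
A microstate for $(x,y)$ is a tuple of $d\times d$ unitary matrices whose $*$--moments lie in a given neighborhood $\mathcal O$ of those of $(x,y)$.
Let $\operatorname{Cov}_\delta(x:y;\mathcal O,d)$ be the least number of unitary conjugacy orbits whose $\delta$--neighborhoods, for the normalized $2$--norm, cover the $x$--parts of all such microstates. Put
\[
h_\delta(x:M)=\inf_{y,\mathcal O}\ \limsup_{d\to\infty}d^{-2}\log\operatorname{Cov}_\delta(x:y;\mathcal O,d).
\]
For diffuse $N\subseteq M$, the entropy $h(N:M)$ is the supremum of $h_\delta(x:M)$ over all $\delta>0$ and all finite tuples $x$ from a generating set of unitaries of $N$.
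It does not depend on the generating set \cite[Appendix A]{H}.
(The usual self--adjoint formulation is recovered by taking real and imaginary parts.)
One writes $h(N)=h(N:N)$. The definition gives $h(N)\ge h(N:M)$ and
\begin{equation}\label{eq:tri}
h_{2\delta}(x:M)\le h_\delta(x':M)\qquad\text{if }\|x-x'\|_2<\delta .
\end{equation}

\begin{theorem}[\cite{J,H,HJK}]\label{thm:h}
Diffuse amenable algebras have $h=0$. A free product of two diffuse algebras which embed in $R^\omega$ has $h=\infty$.
For a II$_1$--factor $M$ we have $h(M_\gamma)=\gamma^{-2}h(M)$.
\end{theorem}

By asymptotic freeness \cite{V1}, microstates for $P$ extend to microstates for $P*L(\F_\infty)$. Hence
\begin{equation}\label{eq:pres}
h\bigl(L(\F_2):L(\F_2)*L(\F_\infty)\bigr)=h(L(\F_2))=\infty .
\end{equation}

\begin{theorem}[\cite{D,DR}]\label{thm:DR}
We have $R*L(\F_\infty)\cong L(\F_\infty)$. If $P$ and $P'$ are II$_1$--factors and $0<\gamma<1/\sqrt2$, then
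\[
(P*P')_\gamma\cong P_\gamma*P'_\gamma*L(\F_{\gamma^{-2}-1}).
\]
\end{theorem}

The case $\gamma=\frac12$ is Theorem 3.5(iii) of \cite{D}.

For a countable set $\Omega$ of \emph{letters}, let $F(\Omega)$ be the free group on $\Omega$, and write $L(\Omega)=L(F(\Omega))$.
Elements of the group algebra will be called \emph{polynomials}.
For $X\subseteq\Omega$, let $|g|_X$ be the number of letters from $X^{\pm1}$ in the reduced word $g$.
The \emph{energy} of $a=\sum a(g)g\in L(\Omega)$ with respect to $X$ is
\[
\En_X(a)=\sum_g|a(g)|^2\,|g|_X .
\]

Throughout, $G$ denotes Hall's universal group \cite{Ha}.
It is countably infinite, locally finite and simple, so it is ICC and $L(G)\cong R$.
Moreover, if $G_0\subseteq G$ is a finite subgroup and $H\supseteq G_0$ is any finite group, then some embedding $H\to G$ is the identity on $G_0$.

\begin{lemma}\label{lem:swindle}
Let $\Omega$ be a countable $G$--set with finite stabilizers and infinitely many free orbits.
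Then $L(\Omega)\cong L(G\times\Nat)$ equivariantly.
The algebra $L(F(\Omega)\rtimes G)$ is isomorphic to $L(\F_\infty)$, and $L(G)$ has trivial relative commutant in it.
\end{lemma}

\begin{proof}
Replace each letter, by means of one fixed Borel function, with a semicircular generator of its von Neumann algebra.
This identifies $L(\Omega)$ equivariantly with the free Gaussian functor \cite{VDN} applied to the real representation $\ell^2(\Omega)$.
Let $\rho$ be the infinite multiple of the real regular representation.
Then $\ell^2(\Omega)\cong\pi\oplus\rho$, where $\pi\oplus\pi'\cong\rho$ for some $\pi'$, because stabilizers are finite.
So $\ell^2(\Omega)\cong\pi\oplus(\pi'\oplus\pi)^{\oplus\infty}\cong\rho$, which proves the first assertion.
The second follows because $F(G\times\Nat)\rtimes G=G*\F_\infty$.
Finally, every nontrivial element of $F(\Omega)\rtimes G$ has infinitely many $G$--conjugates, since $G$ is ICC and nontrivial words have finite stabilizers.
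\end{proof}

\section{The flow of a system of words}

\begin{definition}
Let $2\le m'<m$. A \emph{system of words of type $(m,m')$} consists of disjoint countable sets $X$ and $Y$ and, for each $y\in Y$, a product $w_y$ of $m$ distinct letters of $X$, such that each $x\in X$ occurs in exactly $m'$ of the words.
Its \emph{graph} $\Gc$ has vertex set $X\cup Y$, with $x$ joined to $y$ when $x$ occurs in $w_y$. We put
\[
\kappa=1-\frac{m'}m,\qquad q=\frac{m'-1}{m-1}\le1-\kappa,\qquad Q=(m-1)(m'-1).
\]
\end{definition}

In this section we fix such a system, an integer $J\ge0$, and a set $\Omega=X\sqcup Y\sqcup W$.
Define an endomorphism $\varphi$ and an automorphism $\nu$ of $F(\Omega)$, both fixing $X\cup W$, by
\[
\varphi(y)=w_y,\qquad \nu(y)=yw_y\qquad(y\in Y).
\]

Regard $e=(g,x)\in\Es=F(X)\times X$ as the edge from $g$ to $gx$ in the Cayley tree of $F(X)$.
Regard $z=(g,y)\in\Zs=F(X)\times Y$ as the segment from $g$ to $gw_y$.
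Write $e\sim z$ if $e$ lies on $z$.
This makes $\Es\cup\Zs$ into a graph $\tilde\Gc$, and forgetting $g$ is a covering map $\tilde\Gc\to\Gc$.

Let $S_y\in W^*(y)$ be the logarithm with $\exp(\ii S_y)=y$ that is uniformly distributed on $[-\pi,\pi]$.
For $z=(g,y)$ put $S_z=gS_yg^{-1}$.
The $S_z$ are free, with $\tau(S_z)=0$ and $\|S_z\|_2<2$. Define
\[
\xi_e=\sum_{j=0}^J\lambda_j\sum_p S_{\operatorname{end}(p)},\qquad
\lambda_j=\frac{(-1)^j}{m(m-1)^j},
\]
where $p$ runs over the nonbacktracking paths of length $2j+1$ in $\tilde\Gc$ that start at $e$.
Write $\xi_x=\xi_{(1,x)}$, so that $\xi_{(g,x)}=g\xi_xg^{-1}$.

Consider the sum of $\xi_e$ over all $e\sim(1,y)$.
A nonbacktracking path of length $2j$ from $(1,y)$ contributes to it with coefficient $m\lambda_0=1$ if $j=0$, and with coefficient $\lambda_{j-1}+(m-1)\lambda_j=0$ if $1\le j\le J$. Therefore
\begin{equation}\label{eq:solve}
\sum_{e\sim(1,y)}\xi_e=S_y+\Delta_y,\qquad \Delta_y=\lambda_J\sum_pS_{\operatorname{end}(p)},
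\end{equation}
where now $p$ runs over the $m(m'-1)Q^J$ nonbacktracking paths of length $2J+2$ from $(1,y)$.
If $\Gc$ has girth greater than $4J+4$, the endpoints in each of these formulas are distinct.
Since $\lambda_j^2Q^j=q^j/m^2$, we then have
\begin{equation}\label{eq:norms}
\|\xi_x\|_2^2\le\frac{4m'}{m^2}\sum_{j\ge0}q^j\le\frac4{m-m'},\qquad \|\Delta_y\|_2^2\le4q^J .
\end{equation}

The next lemma is the flow of \cite[\S3]{O}, for infinitely many letters.

\begin{lemma}\label{lem:flow}
There is a one--parameter group $(\beta_t)$ of automorphisms of $L(\Omega)$, fixing $Y\cup W$, such that $\frac d{dt}\beta_t(x)=\beta_t(\ii\xi_xx)$ in norm for $x\in X$.
It commutes with every permutation of $\Omega$ that preserves the system of words.
\end{lemma}

\begin{proof}
Let $\Ac\subseteq L(\Omega)$ be the algebraic free product of the group algebra of $F(X)$ and the algebras $W^*(v)$, $v\in Y\cup W$.
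Let $\ds$ be the $*$--derivation of $\Ac$ that vanishes on each $W^*(v)$ and has $\ds x=\ii\xi_xx$.
For $g\in F(X)$ we have $\ds g=\ii\xi(g)g$, where $\xi(g)$ is a finite real combination of the $S_z$.

We claim that $\tau\circ\ds=0$.
Let $\Ac_0$ be the algebra generated by the free family of abelian algebras $gW^*(v)g^{-1}$, for $g\in F(X)$ and $v\in Y\cup W$.
The spaces $\Ac_0g$ span $\Ac$ and are invariant under $\ds$, and $\tau$ vanishes on $\Ac_0g$ for $g\ne1$.
On $gW^*(v)g^{-1}$ the derivation is $\ii[\xi(g),\cdot\,]$.
So on $\Ac_0$ it is a locally finite real combination of derivations which equal $\ii[S_z,\cdot\,]$ on one member of the family and vanish on the others.
Each of these is annihilated by $\tau$, because conjugating one member of a free family by a unitary from another does not change the joint distribution.
This proves the claim.

Now solve $u_x'=\ii\xi_x(u)u_x$, $u_x(0)=x$, in the Banach space $\ell^\infty(X,L(\Omega))$.
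Here $\xi_x(u)$ is obtained from $\xi_x$ by substituting the $u_{x'}$ for the letters $x'\in X$.
The coordinates of this vector field are polynomials of uniformly bounded size, and $\xi_x(u)$ is self--adjoint.
So the solution stays unitary, exists for all $t$, and is real analytic.
For $a\in\Ac$, the $n$th derivative of $\tau(a(u(t)))$ at $0$ is $\tau(\ds^na)=0$, $n\ge1$.
Hence $a\mapsto a(u(t))$ preserves the trace, and it extends to an endomorphism $\beta_t$ of $L(\Omega)$.
Uniqueness of solutions gives $\beta_t\beta_{t'}=\beta_{t+t'}$ and the last assertion.
\end{proof}

\begin{lemma}\label{lem:move}
Suppose that $\Gc$ has girth greater than $4J+4$.
Let $a$ be a polynomial whose letters from $X\cup Y$ are at mutual distance greater than $4J+4$ in $\Gc$.
Then $\En_X(\varphi(a))\le m\,\En_{X\cup Y}(a)$ and
\[
\|\beta_1\varphi(a)-\nu(a)\|_2\le2\Bigl(\frac{\En_X(a)}{m-m'}\Bigr)^{1/2}+2q^{J/2}\sum_g|a(g)|\,|g|_Y .
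\]
\end{lemma}

\begin{proof}
Let $V$ be the set of letters from $X\cup Y$ that occur in $a$.
For $0\le t\le1$, define a homomorphism $\rho_t$ from $F(V\cup W)$ to the unitary group of $L(\Omega)$ by
\[
\rho_t(y)=\exp(\ii(1-t)S_y)\,w_y\qquad(y\in V\cap Y),
\]
fixing the other letters.
Then $\rho_0=\nu$ and $\rho_1=\varphi$.
The images of the letters are Haar unitaries built from disjoint sets of letters, so $\rho_t$ preserves the trace.
In particular $\varphi$ is injective on $F(V\cup W)$, and this gives the first inequality.

By \eqref{eq:solve},
\[
\tfrac d{dt}\beta_t\rho_t(x)=\beta_t(\ii\xi_xx),\qquad
\tfrac d{dt}\beta_t\rho_t(y)=\beta_t\bigl(\ii\exp(\ii(1-t)S_y)\Delta_yw_y\bigr).
\]
So $\beta_{-t}\frac d{dt}\beta_t\rho_t(a)$ is a sum with one term for each occurrence of a letter of $V$ in each word $g$ of $a$.
By \eqref{eq:norms}, the letters of $Y$ contribute at most $2q^{J/2}\sum|a(g)||g|_Y$ to its $2$--norm.
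The letters of $X$ contribute the terms
\begin{equation}\label{eq:terms}
\pm\ii\,a(g)\,\rho_t(g_1)\,\xi_x\,\rho_t(g_2),\qquad g_1g_2=g,
\end{equation}
where $(g_1,x)$ is the edge of the Cayley tree of $F(\Omega)$ crossed at that occurrence.
The triples $(g_1,x,g_2)$ are distinct.

For $x\in V\cap X$, the element $\xi_x$ is a combination of $F(X)$--conjugates of the $S_{y'}$ with $y'$ within distance $2J+1$ of $x$, each $y'$ appearing once.
These $y'$ are not in $V$, and they are different for different $x$.
So the $S_{y'}$ are free from each other and from $B=W^*(X\cup V\cup W)$, which contains the range of $\rho_t$.
For $u,v\in B$ and $x,x'\in V\cap X$ it follows that $\tau(u\xi_xv\xi_{x'})$ equals $\tau(u)\tau(v)\|\xi_x\|_2^2$ if $x=x'$, and $0$ otherwise.
Hence the terms \eqref{eq:terms} are orthogonal, and by \eqref{eq:norms} their sum has squared norm at most $4\En_X(a)/(m-m')$.
Now integrate over $t$.
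\end{proof}

The point of the following estimate is that it does not depend on $m$ or $J$.

\begin{lemma}\label{lem:energy}
If $\Gc$ is a forest, then for every polynomial $b$,
\[
\En_X(\beta_{-1}(b))\le\exp(404\kappa^{-3})\,\En_X(b).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: linearization.}
Let $(\zeta_x)_{x\in X}$ be a standard semicircular family free from $L(\Omega)$, and extend $\beta_t$ by fixing it.
Let $\sigma_u$ be the automorphism that sends $x$ to $\exp(\ii u\zeta_x)x$ for $x\in X$, and fixes the $\zeta_x$ and the other letters.
Write $\partial b=\frac d{du}\sigma_u(b)|_{u=0}$ whenever this exists in norm.
For $g,g'\in F(\Omega)$, freeness shows that $\tau(g'^{-1}\sigma_u(g))$ equals $\tau(\exp(\ii u\zeta_x))^{|g|_X}$ if $g=g'$, and $0$ otherwise.
It follows that $\|\partial b\|_2^2=\En_X(b)$.

Let $\Hc$ be the $L^2$--closed $L(\Omega)$--bimodule generated by the $\zeta_x$.
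It is the direct sum of the coarse bimodules that they generate.
In Step 2 we show that
\[
A\zeta_x=\partial\xi_x+\ii[\xi_x,\zeta_x]
\]
defines a bounded bimodule map of $\Hc$, with $\|A\|\le202\kappa^{-3}$. Assume this for now.

The family $(\sigma_u\beta_t(x))_x$ solves the differential equation of Lemma \ref{lem:flow} with initial value $(\exp(\ii u\zeta_x)x)_x$, so it depends smoothly on $(u,t)$.
Define $\eta_x(t)$ by $\partial\beta_t(x)=\ii\eta_x(t)\beta_t(x)$. Differentiating, we get
\[
\eta_x'=\partial\beta_t(\xi_x)+\ii[\beta_t(\xi_x),\eta_x],\qquad\eta_x(0)=\zeta_x .
\]
By the Leibniz rule, the right hand side is obtained from $A\zeta_x$ by applying $\beta_t$ to the coefficients and replacing each $\zeta_{x'}$ with $\eta_{x'}$.
This is a linear equation for bounded families $(\eta_x)$ in $L^2$, with uniformly bounded coefficients, so its solution is unique.

Let $\Xi_t$ solve $\Xi_t'=\Xi_t\,\beta_tA\beta_{-t}$, $\Xi_0=1$, in the strong topology on $\Hc$.
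It is a bimodule map of norm at most $\exp(|t|\,\|A\|)$, and $(\Xi_t\zeta_x)_x$ solves the same linear equation.
So $\eta_x(t)=\Xi_t\zeta_x$, and therefore $\partial\beta_t(b)=\Xi_t\beta_t(\partial b)$.
Taking norms proves the lemma.

\emph{Step 2: the norm of $A$.}
For $e=(g,x)$ put $\zeta_e=g\zeta_xg^{-1}$.
The graph $\tilde\Gc$ is a forest; let $d$ denote its distance.
We have $\xi_e=\sum_zc(e,z)S_z$, where $c(e,z)=\lambda_j$ if $d(e,z)=2j+1\le2J+1$, and $c(e,z)=0$ otherwise.
Let $\chi_{e,z}:\Es\to\{0,\pm1\}$ be the oriented path in the Cayley tree from the terminal vertex of $e$ to the initial vertex of $z$.
For $g\in F(X)$, the element $-\ii(\partial g)g^{-1}$ is the signed sum of the $\zeta_{e'}$ along the path from $1$ to $g$.
Consequently
\[
A\zeta_e=\ii\sum_{z,e'}B_z(e',e)\,[\zeta_{e'},S_z],\qquad B_z(e',e)=c(e,z)\chi_{e,z}(e').
\]

Let $P=\Ac_0''$, with $\Ac_0$ as in the proof of Lemma \ref{lem:flow}.
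The map $u\otimes e\otimes v\mapsto u\zeta_ev$ identifies $L^2(P)\otimes\ell^2(\Es)\otimes L^2(L(\Omega))$ with $\Hc$.
It turns $-\ii A$ into the difference of two sums of the form $\sum_zB_z\otimes S_z$.
In one of them $S_z$ acts from the left on the third factor, and in the other from the right on the first.

We apply the free Khintchine inequality (see \cite{V1,RX}), whose proof we recall.
Let $p_z$ project onto the reduced words that begin in $W^*(S_z)$.
The $p_z$ are mutually orthogonal and $S_z=p_zS_z+(1-p_z)S_zp_z$.
So $\|\sum B_z\otimes S_z\|\le\pi(\operatorname{col}B+\operatorname{row}B)$, where
\[
\operatorname{col}B=\Bigl\|\sum_zB_z^*B_z\Bigr\|^{1/2},\qquad
\operatorname{row}B=\Bigl\|\sum_zB_zB_z^*\Bigr\|^{1/2}.
\]
Thus $\|A\|\le2\pi(\operatorname{col}B+\operatorname{row}B)$.

Let $D_i:\ell^2(\Es)\to\ell^2(\Zs)$ have entry $1$ at pairs at distance $2i+1$, and $0$ elsewhere.
Counting as in \cite{Hg} gives
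\begin{equation}\label{eq:haag}
\|D_i\|\le(2i+2)\,(mQ^i)^{1/2}.
\end{equation}
Indeed, choose an end in each component of $\tilde\Gc$, so that every vertex has one parent.
If $d(e,z)=2i+1$, then for some $0\le k\le2i+1$ the $k$th ancestor of $e$ is the $(2i+1-k)$th ancestor of $z$.
For fixed $k$, the matrix of this relation is a direct sum of blocks of ones, each with at most $mQ^i$ entries.

Suppose that $B_z(e',e)\ne0$, and let $e,z_0,e_1,z_1,\dots,e_j,z_j=z$ be the geodesic in $\tilde\Gc$.
The union of the segments $z_0,\dots,z_j$ is a connected subset of the Cayley tree containing both ends of $\chi_{e,z}$.
So $e'\sim z_i$ for some $i$.
If $i$ is the largest such index, then $z_i$ is the neighbor of $e'$ in the direction of $z$.
Hence
\[
|B_z(e',e)|\le\sum_{i,l\ge0}|\lambda_{i+l}|\,C^{il}_z(e',e),
\]
where $C^{il}_z(e',e)$ is defined as follows.
It is $1$ if $d(e',z)=2l+1$ and the neighbor $z_*$ of $e'$ in the direction of $z$ lies on the geodesic from $e$ to $z$, with $d(e,z_*)=2i+1$.
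Otherwise it is $0$.

A given $z_*$ arises from at most $mQ^l$ pairs $(e',z)$, and from at most $mQ^{i+l}$ pairs $(e,z)$.
So for $f\ge0$ in $\ell^2(\Es)$,
\[
\sum_z\|C_z^{il}f\|^2\le mQ^l\|D_if\|^2,\qquad
\sum_z\|(C_z^{il})^*f\|^2\le mQ^{i+l}\|D_0f\|^2 .
\]
With \eqref{eq:haag}, the identity $|\lambda_j|\,mQ^{j/2}=q^{j/2}$ and the bound $1-\sqrt q\ge\kappa/2$, we obtain
\[
\operatorname{col}B+\operatorname{row}B\le\sum_{i,l\ge0}(2i+4)\,q^{(i+l)/2}\le\frac4{(1-\sqrt q)^3}\le\frac{32}{\kappa^3}.
\]
Therefore $\|A\|\le64\pi\kappa^{-3}\le202\kappa^{-3}$.
\end{proof}

\section{Equivariant substitutions}

A locally finite group cannot act with finitely many orbits and finite stabilizers on one of the forests above.
It can, however, act on graphs which agree with such a forest on large balls, and this is enough.

\begin{theorem}\label{thm:sub}
Let $K\subseteq K'$ be finite subgroups of $G$.
Let $Y$ be the union of $n\ge1$ copies of $G/K$, let $X$ be the union of $n'>n[K':K]$ copies of $G/K'$, and let $\Omega=X\sqcup Y\sqcup W$ be a countable $G$--set.
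For an integer $r\ge2$ put
\[
m=rn',\qquad m'=rn[K':K],\qquad\kappa=1-m'/m .
\]
Let $\Pc$ be a finite set of polynomials and let $\epsilon>0$.
Then there are a $G$--invariant system of words of type $(m,m')$ on $X\cup Y$, with substitution $\varphi$, and an equivariant automorphism $\alpha$ of $L(\Omega)$ fixing $W$, such that for every $a\in\Pc$:
\begin{enumerate}
\item[(i)] $\En_X(\varphi(a))\le m\,\En_{X\cup Y}(a)$ and
\[
\|\alpha\varphi(a)-a\|_2\le2\Bigl(\frac{\En_X(a)}{m-m'}\Bigr)^{1/2}+\epsilon;
\]
\item[(ii)] there is a polynomial $a'$ with $\|\alpha(a')-a\|_2\le\epsilon$ and
\[
\En_X(a')\le m\exp(404\kappa^{-3})\,\En_{X\cup Y}(a).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $J$ so that the last term in Lemma \ref{lem:move} is at most $\epsilon$ for all $a\in\Pc$.
Choose a finite subgroup $G_0\subseteq G$ containing $K'$ and coset representatives of all letters from $X\cup Y$ that occur in $\Pc$.
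Let $\hat G$ be the multiple HNN extension of $G_0$ with stable letters
\[
u_{ijl}\qquad(1\le i\le n,\ 1\le j\le n',\ 1\le l\le r),
\]
each commuting with $K$.
It is virtually free, hence residually finite.

If $p:\hat G\to H$ is a homomorphism that is injective on $G_0$, we define words on $n'$ copies of $H/K'$, indexed by $n$ copies of $H/K$, by
\begin{equation}\label{eq:words}
w_{(gK,i)}=\prod_{(j,l)}\bigl(g\,p(u_{ijl})K',\,j\bigr),
\end{equation}
the product being in lexicographic order.
This is well defined and $H$--equivariant.
The words have length $m$, and every letter has $m'$ occurrences.

First take $H=\hat G$ and $p=\mathrm{id}$, and call the resulting graph $\hat\Gc$.
Call a vertex \emph{basic} if it has a representative in $G_0$.
A nonbacktracking path of positive length from a basic vertex ends at the coset of a product of elements of $G_0$ and stable letters with alternating exponents.
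A subword $uku^{-1}$ or $u^{-1}ku$, with $u$ a stable letter and $k\in K$, would be a backtrack.
By Britton's lemma, the product is therefore not in $G_0$, and the endpoint is not basic.
So distinct basic vertices lie in distinct components.
Since every vertex is a translate of a basic one, $\hat\Gc$ is a forest.

Regard each $a\in\Pc$ as a polynomial in the basic vertices and $W$, and mark the objects of \S2 for $\hat\Gc$ with hats.
As $\hat\nu$ permutes the words and $|\hat\nu(g)|_{\hat X}\le m|g|_{\hat X\cup\hat Y}$, Lemma \ref{lem:energy} shows that $\hat\beta_{-1}\hat\nu(a)$ satisfies the energy bound in (ii).
Truncating its Fourier series, we get a polynomial $a'$ with the same bound and
\begin{equation}\label{eq:trunc}
\|\hat\beta_{-1}\hat\nu(a)-a'\|_2<\epsilon/2 .
\end{equation}
Let $V$ be the finite set of vertices of $\hat\Gc$ that are basic or occur in some $a'$.

By residual finiteness and the extension property of $G$, there is a homomorphism $p:\hat G\to G$ that is the identity on $G_0$ and is injective on any prescribed finite set.
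Let $\Gc$ be the graph of \eqref{eq:words} for $H=G$.
The induced map $\hat\Gc\to\Gc$ respects the words and is bijective on the edges at each vertex.
So, given $\varrho$, we can choose $p$ so that it identifies the $\varrho$--neighborhood of $V$ with the $\varrho$--neighborhood of its image.
For large $\varrho$ the girth of $\Gc$ exceeds $4J+4$, and so do the distances between basic vertices.
Put $\alpha=\nu^{-1}\beta_1$.
It is equivariant and fixes $W$, and (i) is Lemma \ref{lem:move}.

For (ii), transport $a'$ by this identification and view both flows in the free group factor on the union of the two alphabets.
The expression $\xi_x$ depends only on the ball of radius $2J+2$ about $x$.
As a function of the unitaries substituted for its letters, it is bounded and Lipschitz in the operator norm, with constants depending only on $m$ and $J$.
Let $f_j(t)$ be the supremum of $\|\beta_{-t}(x)-\hat\beta_{-t}(x)\|$ over all $x$ within distance $\varrho-j(2J+2)$ of $V$.
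Then $f_0\le2$ and $f_{j+1}(t)\le C\int_0^tf_j$ for $t\ge0$, where $C=C(m,J)$.
So $f_j(1)\le2C^j/j!$.
The polynomial $\nu(a)=\hat\nu(a)$ involves only vertices within distance $1$ of $V$.
Hence $\|\beta_{-1}\nu(a)-\hat\beta_{-1}\hat\nu(a)\|<\epsilon/2$ when $\varrho$ is large.
Since $\alpha^{-1}=\beta_{-1}\nu$, (ii) follows from \eqref{eq:trunc}.
\end{proof}

\section{Construction and compressions of $\Nc_s$}

Fix subgroups $K_0\subset K_1\subset\cdots$ of $G$ with $|K_k|=4^k$.
From now on, $\Omega$ is the $G$--set that consists of infinitely many copies of $G/K_k$ for each $k\ge0$.
Put $M=L(F(\Omega)\rtimes G)$, which is isomorphic to $L(\F_\infty)$ by Lemma \ref{lem:swindle}.
Let $(b_i)_{i\ge0}$ be a $\|\cdot\|_2$--dense sequence in $L(\Omega)$.

\begin{theorem}\label{thm:main}
There is a countable group $\Gamma$ such that $N=L(\Gamma)$ is a II$_1$--factor with
\[
N*L(\F_\infty)\cong L(\F_\infty)\qquad\text{and}\qquad0<h(N)<\infty .
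\]
\end{theorem}

\begin{proof}
\emph{Step 1: parameters.}
Let $T_0\subset\Omega$ be the union of two free orbits, and let $x=(x_1,x_2)$ consist of one letter from each.
By Lemma \ref{lem:swindle} applied to $\Omega\setminus T_0$, we have $M\cong W^*(x)*L(\F_\infty)$.
By \eqref{eq:pres} there is $\delta_0>0$ with $h_{2\delta_0}(x:M)>0$.
Choose $\ell_0\ge2$ with $12\,\ell_0^{-1/2}<\delta_0$, and put
\[
p_k=\lceil2^{3k/4}\rceil,\qquad n_0=2,\qquad n_{k+1}=2n_k+p_k .
\]
The sequence $2^{-k}n_k$ is bounded, because $\sum2^{-k}p_k<\infty$.

We will apply Theorem \ref{thm:sub} at times $t=0,1,2,\dots$, with $\epsilon=2^{-t}\ell_0^{-1/2}$ and with the following parameters:
\[
\begin{array}{c|ccccc}
 t& K & K' & n & n' & r\\ \hline
2k & K_k & K_{k+1} & n_k & 4n_k+p_k & 2\\
2k+1 & K_{k+1} & K_{k+1} & 2n_k & 2n_k+p_k & \lceil4^k\ell_{2k+1}\rceil
\end{array}
\]
Here $\ell_{t+1}=\ell_t\,m_t\exp(404\kappa_t^{-3})$, where $m_t$ and $\kappa_t$ are the values of $m$ and $\kappa$ at time $t$.
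For $t=2k,2k+1$ we have $\kappa_t^{-3}=O(2^{3k/4})$.
Also $\log m_{2k}=O(k+1)$ and $\log m_{2k+1}\le\log\ell_{2k+1}+O(k+1)$.
So $\log\ell_{2k+2}\le2\log\ell_{2k}+O(2^{3k/4})$, and $2^{-k}\log\ell_{2k}$ is bounded. Thus
\begin{equation}\label{eq:H}
H:=\sup_k\,4^{-k}n_k\log\ell_{2k}<\infty .
\end{equation}

\emph{Step 2: the induction.}
We construct disjoint finite unions of orbits $T_t,W_t\subset\Omega$, equivariant automorphisms $\theta_t$ of $L(\Omega)$, and finite sets $\Pc_t$ of polynomials in the letters $T_t\cup W_t$.
The set $T_{2k}$ will consist of $n_k$ copies of $G/K_k$.
Start with $T_0$, with $\theta_0=\mathrm{id}$, and with $\Pc_0=\{x_1,x_2\}$ and $W_0=\emptyset$.

At time $t$, first enlarge $\Pc_t$ so that it contains a letter from each orbit of $T_t$ and, for each $i\le t$, a polynomial $a$ with $\|\theta_t(a)-b_i\|_2\le2^{-t}$.
Next enlarge $W_t$ so that it contains at least $t$ free orbits and all orbits outside $T_t$ that occur in $\Pc_t$.
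Then choose $X$ and $Y$ as follows.
\begin{itemize}
\item If $t=2k$, let $Y=T_t$, and let $X$ consist of $4n_k+p_k$ copies of $G/K_{k+1}$ disjoint from $T_t\cup W_t$.
\item If $t=2k+1$, split $T_t$ into a union $Y$ of $2n_k$ orbits and a union $X$ of $n_{k+1}$ orbits.
\end{itemize}
Theorem \ref{thm:sub}, applied to $\Pc_t$, gives $\varphi_t$, $\alpha_t$ and polynomials $a'$. Put
\[
T_{t+1}=X,\quad W_{t+1}=W_t\cup Y,\quad\theta_{t+1}=\theta_t\alpha_t,\quad
\Pc_{t+1}=\{\varphi_t(a),\,a'\mid a\in\Pc_t\}.
\]

Write $\mu_t(a)=\En_{T_t}(a)/\ell_t$.
For $a\in\Pc_t$ we have $\En_{X\cup Y}(a)=\En_{T_t}(a)$, so
\begin{equation}\label{eq:mu}
\mu_{t+1}(\varphi_t(a))\le\mu_t(a),\qquad\mu_{t+1}(a')\le\mu_t(a).
\end{equation}
If $t$ is even, then $\En_X(a)=0$.
If $t=2k+1$, then $m-m'=rp_k\ge4^k\ell_t$.
Hence
\begin{equation}\label{eq:step}
\|\theta_{t+1}\varphi_t(a)-\theta_t(a)\|_2\le2^{-t}\ell_0^{-1/2}+
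\begin{cases}0,&t=2k,\\ 2^{1-k}\mu_t(a)^{1/2},&t=2k+1.\end{cases}
\end{equation}

\emph{Step 3: the limit.}
The map $\varphi_t$ sends $F(T_t)$ into $F(T_{t+1})$ and fixes $W_t$.
Let $\Lambda$ be the direct limit of the groups $F(T_t)$ under these maps, which are not assumed injective, and let $W_\infty=\bigcup W_t$.
The direct limit of the groups $F(T_t\cup W_t)$ is $\Lambda*F(W_\infty)$.
For $g\in F(T_t\cup W_t)$ define
\[
\theta(g)=\lim_{j\to\infty}\theta_j\,\varphi_{j-1}\cdots\varphi_t(g)\qquad\text{in }\|\cdot\|_2 .
\]
For a letter of $W_t$ the sequence is constant.
For a letter of $T_t$ it converges by \eqref{eq:mu}, \eqref{eq:step} and equivariance.
So it converges for all $g$, and $\theta$ is an equivariant homomorphism from $\Lambda*F(W_\infty)$ to the unitary group.
The trace of $\theta(g)$ is $1$ if $g$ eventually becomes trivial, and $0$ otherwise.
Thus $\theta$ extends to an equivariant embedding $L(\Lambda)*L(W_\infty)\to L(\Omega)$.
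Summing \eqref{eq:step} gives
\begin{equation}\label{eq:tail}
\|\theta(a)-\theta_t(a)\|_2\le2^{-t/2}\bigl(6\mu_t(a)^{1/2}+2\ell_0^{-1/2}\bigr)\qquad(a\in\Pc_t).
\end{equation}

We claim that $\theta$ is onto.
Fix $i\le t$, and take $a_t\in\Pc_t$ with $\|\theta_t(a_t)-b_i\|_2\le2^{-t}$.
For $j\ge t$ put $a_{j+1}=a_j'\in\Pc_{j+1}$.
Theorem \ref{thm:sub}(ii) gives $\|\theta_j(a_j)-b_i\|_2\le3\cdot2^{-t}$ for all $j\ge t$.
By \eqref{eq:mu} the numbers $\mu_j(a_j)$ are bounded, so \eqref{eq:tail} gives $\|\theta(a_j)-\theta_j(a_j)\|_2\to0$.
Hence $b_i$ is within $3\cdot2^{-t}$ of the $\|\cdot\|_2$--closure of the range of $\theta$.
As $t$ is arbitrary and the range is a von Neumann subalgebra, the claim follows.

Put $\Gamma=\Lambda\rtimes G$ and $N=L(\Gamma)$.
By Lemma \ref{lem:swindle}, $L(W_\infty)\cong L(G\times\Nat)$ equivariantly.
Since $(\Lambda*F(G\times\Nat))\rtimes G=\Gamma*\F_\infty$, taking crossed products gives
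\[
N*L(\F_\infty)\cong M\cong L(\F_\infty).
\]
We regard $N$ as a subalgebra of $M$ by means of $\theta$.
It contains $L(G)$, whose relative commutant in $M$ is trivial, so it is a II$_1$--factor.

\emph{Step 4: the entropy.}
By \eqref{eq:tail}, $\|\theta(x_i)-x_i\|_2\le8\ell_0^{-1/2}$ for $i=1,2$.
So $\|\theta(x)-x\|_2<\delta_0$, and by \eqref{eq:tri},
\[
h(N)\ge h(N:M)\ge h_{\delta_0}(\theta(x):M)\ge h_{2\delta_0}(x:M)>0 .
\]

For the upper bound, let $v=(v_1,\dots,v_c)$ be a tuple in $\Gamma$ and let $0<\delta<1$.
Let $z_1,\dots,z_{n_k}\in\Gamma$ be the images of the base points of the orbits of $T_{2k}$.
They commute with $K_k$.
Since $\varphi_t$ multiplies lengths by at most $m_t$, there is a constant $C\ge1$, depending only on $v$, with the following property for all large $k$.
Each $v_j$ is a product of at most $C\ell_{2k}$ factors $z_i^{\pm1}$, interspersed with elements of some finite subgroup $G_k\supseteq K_k$ of $G$.

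Fix such a $k$, and let $y$ list the $z_i$ and the elements of $G_k$.
Let $\pi_d$ be the $d$--dimensional representation of $G_k$ that is a multiple of the regular representation plus a trivial one of dimension less than $|G_k|$.
If $\mathcal O$ is small and $d$ is large, then every microstate for $(v,y)$ can be unitarily conjugated so that its $G_k$--part is as close as we wish to $\pi_d$.
Averaging over $K_k$ and taking polar parts, we may then approximate its $z_i$--parts, as closely as we wish, by unitaries $Z_i\in\pi_d(K_k)'$.
So we may assume that its $v$--part is within $\delta/2$ of the above products evaluated at $\pi_d$ and the $Z_i$.

The algebra $\pi_d(K_k)'$ has real dimension $(2\cdot4^{-k}+o(1))d^2$.
Hence for $0<\delta'<1$ its unitary group contains a $\delta'$--net of cardinality at most $(3/\delta')^{(2\cdot4^{-k}+o(1))d^2}$.
Take $\delta'=\delta/(2\sqrt c\,C\ell_{2k})$.
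Replacing each $Z_i$ by a point of the net changes the tuple of products by at most $\delta/2$. Therefore
\[
h_\delta(v:N)\le2\cdot4^{-k}n_k\log\bigl(6\sqrt c\,C\ell_{2k}/\delta\bigr).
\]
Let $k\to\infty$.
Since $4^{-k}n_k\to0$, \eqref{eq:H} gives $h_\delta(v:N)\le2H$.
This bound does not depend on $v$ or $\delta$, so $h(N)\le2H$.
\end{proof}

\begin{definition}
Let $N$ be as in Theorem \ref{thm:main}.
For $0<s<\infty$, let $\Nc_s$ be the amplification of $N$ by $(h(N)/s)^{1/2}$.
Put $\Nc_0=R$ and $\Nc_\infty=L(\F_2)$.
\end{definition}

\begin{theorem}\label{thm:comp}
For $0\le s\le\infty$ and $0<\gamma<\infty$ we have $(\Nc_s)_\gamma\cong\Nc_{s/\gamma^2}$ and $h(\Nc_s)=s$.
\end{theorem}

\begin{proof}
The first formula holds by definition for $0<s<\infty$, by uniqueness of $R$ for $s=0$, and by \eqref{eq:old} and \eqref{eq:O} for $s=\infty$.
The second is Theorem \ref{thm:h}.
\end{proof}

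\section{Free products}

\begin{theorem}\label{thm:add}
$\Nc_s*\Nc_{s'}\cong L(\F_2)$ for all $0\le s,s'\le\infty$.
\end{theorem}

\begin{proof}
Call a II$_1$--factor $P$ \emph{stably free} if $P*L(\F_\infty)\cong L(\F_\infty)$.
The factors $R$, $N$ and $L(\F_2)$ are stably free.
If $P$ is stably free, then so is $P_\gamma$.
Indeed, all amplifications of $L(\F_\infty)$ are isomorphic to it, so for small $\gamma'$ two applications of Theorem \ref{thm:DR} give
\[
(P_\gamma*L(\F_\infty))_{\gamma'}\cong P_{\gamma\gamma'}*L(\F_\infty)\cong(P*L(\F_\infty))_{\gamma\gamma'}\cong L(\F_\infty).
\]
Thus every $\Nc_s$ is stably free.
By Theorem \ref{thm:DR} and \eqref{eq:O},
\[
(\Nc_s*\Nc_{s'})_{1/2}\cong\Nc_{4s}*\Nc_{4s'}*L(\F_3)\cong\Nc_{4s}*\Nc_{4s'}*L(\F_\infty)\cong L(\F_\infty).
\]
Now amplify by $2$ and use \eqref{eq:O} again.
\end{proof}

\begin{corollary}
For $0<s<\infty$, the $\Nc_s$ are mutually nonisomorphic, nonamenable, freely complemented subfactors of $L(\F_2)$.
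Each has fundamental group $\{1\}$.
None is an interpolated free group factor, or any other free product of two diffuse algebras.
Nevertheless, the free product of any finite number $n\ge2$ of them is $L(\F_2)$.
\end{corollary}

\begin{proof}
Combine Theorems \ref{thm:h}, \ref{thm:comp} and \ref{thm:add}, noting that subalgebras of $L(\F_2)$ embed in $R^\omega$.
\end{proof}

If we give up control of the word lengths, then the discarded letters can be substituted as well, and no complement remains.

\begin{theorem}
There is a countable ICC group $\Gamma'$ of fixed price $1$, and hence with $b_1^{(2)}(\Gamma')=0$, such that $L(\Gamma')\cong L(\F_2)$.
\end{theorem}

\begin{proof}
Let $T\subset\Omega$ be a nonempty finite union of orbits, let $\Pc$ be a finite set of polynomials in $T$, and let $\epsilon>0$.
We claim that for all large $k$ there are a union $T'$ of two copies of $G/K_k$, an equivariant homomorphism $\varphi:F(T)\to F(T')$ and an equivariant automorphism $\alpha$ of $L(\Omega)$ with $\|\alpha\varphi(a)-a\|_2<\epsilon$ for $a\in\Pc$.

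To see this, first use Theorem \ref{thm:sub} to substitute the orbits of $T$, one at a time, by words in new copies of $G/K_k$.
Then, as long as more than two of these copies remain, substitute one of them by words in the others.
At each of these finitely many steps, the error in Theorem \ref{thm:sub}(i) on the current images of $\Pc$ is as small as we wish when $r$ is large.
Composing the steps proves the claim.

Start with $\theta_0=\mathrm{id}$ and any two orbits $T_0$.
Given $\theta_t$ and $T_t$, choose a finite set $\Pc_t$ of polynomials which contains $\varphi_{t-1}(\Pc_{t-1})$ if $t>0$, a letter from each orbit of $T_t$, and approximations within $2^{-t}$ to $\theta_t^{-1}(b_i)$ for $i\le t$.
Let $T$ be the union of the orbits that occur in $\Pc_t$.
Apply the claim with $\epsilon=2^{-t}$ and some $k>t$ to get $T_{t+1}$, $\varphi_t$ and $\alpha_t$, and put $\theta_{t+1}=\theta_t\alpha_t$.

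Let $\Lambda'$ be the direct limit of the groups $F(T_t)$.
As in Step 3 of the proof of Theorem \ref{thm:main}, we obtain an equivariant embedding $\theta:L(\Lambda')\to L(\Omega)$.
It satisfies $\|\theta\varphi_t(a)-\theta_t(a)\|_2\le2^{1-t}$ for $a\in\Pc_t$, so it is onto.
For $\Gamma'=\Lambda'\rtimes G$ we get $L(\Gamma')\cong M\cong L(\F_2)$. In particular $\Gamma'$ is ICC.

For any $t_0$, the group $\Gamma'$ is generated by $G$ together with, for each $t\ge t_0$, two elements that commute with $K_t$.
Consider a free probability measure preserving action of $\Gamma'$.
The orbit relation of $G$ is hyperfinite and has cost $1$.
To generate the whole orbit relation, an element commuting with $K_t$ need only be added on a fundamental domain for $K_t$.
So the cost is at most $1+2\sum_{t\ge t_0}4^{-t}$ for every $t_0$, and hence it equals $1$.
Finally, $b_1^{(2)}(\Gamma')\le\operatorname{cost}-1=0$ by \cite{G}.
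\end{proof}

\begin{remark}
By Theorems \ref{thm:comp} and \ref{thm:add}, the entropy of a freely complemented subfactor of $L(\F_2)$ can be any number in $[0,\infty]$.
The value $0$ is taken only by $R$ when the entropy is computed in the presence of $L(\F_2)$, by the solution of the Peterson--Thom conjecture \cite[Corollary 3.1]{HJK2}.
By analogy with Ornstein's theorem on Bernoulli shifts, one may ask whether every stably free II$_1$--factor $P$ is isomorphic to $\Nc_{h(P)}$.
We have not been able to decide this.
In particular, we do not claim that the family $(\Nc_s)$ is independent of the choices made in \S4.
\end{remark}

\begin{thebibliography}{99}

\bibitem{D} K. Dykema, \emph{Interpolated free group factors}, Pacific J. Math. \textbf{163} (1994), 123--135.

\bibitem{DR} K. Dykema and F. R\u adulescu, \emph{Compressions of free products of von Neumann algebras}, Math. Ann. \textbf{316} (2000), 61--82.

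\bibitem{G} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES \textbf{95} (2002), 93--150.

\bibitem{Hg} U. Haagerup, \emph{An example of a non nuclear C$^*$--algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979), 279--293.

\bibitem{Ha} P. Hall, \emph{Some constructions for locally finite groups}, J. London Math. Soc. \textbf{34} (1959), 305--319.

\bibitem{H} B. Hayes, \emph{$1$--bounded entropy and regularity problems in von Neumann algebras}, Int. Math. Res. Not. (2018), 57--137.

\bibitem{HJK} B. Hayes, D. Jekel and S. Kunnawalkam Elayavalli, \emph{Property (T) and strong $1$--boundedness for von Neumann algebras}, arXiv:2107.03278.

\bibitem{HJK2} B. Hayes, D. Jekel and S. Kunnawalkam Elayavalli, \emph{Consequences of the random matrix solution to the Peterson--Thom conjecture}, arXiv:2308.14109.

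\bibitem{J} K. Jung, \emph{Strongly $1$--bounded von Neumann algebras}, Geom. Funct. Anal. \textbf{17} (2007), 1180--1200.

\bibitem{O} OpenAI, \emph{An isomorphism of the free group factors}, preprint, 23 September 2026, github.com/openai/math.

\bibitem{R} F. R\u adulescu, \emph{Random matrices, amalgamated free products and subfactors of the von Neumann algebra of a free group, of noninteger index}, Invent. Math. \textbf{115} (1994), 347--389.

\bibitem{RX} \'E. Ricard and Q. Xu, \emph{Khintchine type inequalities for reduced free products and applications}, J. Reine Angew. Math. \textbf{599} (2006), 27--59.

\bibitem{S1} D. Shlyakhtenko, \emph{On the II$_1$ factors of Fuchsian groups}, arXiv:2609.11074.

\bibitem{S2} D. Shlyakhtenko, \emph{On the isomorphism of semicircular algebras}, arXiv:2610.19590.

\bibitem{V1} D. Voiculescu, \emph{A strengthened asymptotic freeness result for random matrices with applications to free entropy}, Int. Math. Res. Not. (1998), 41--63.

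\bibitem{V2} D. Voiculescu, \emph{Cyclomorphy}, Int. Math. Res. Not. (2002), 299--332.

\bibitem{VDN} D. Voiculescu, K. Dykema and A. Nica, \emph{Free Random Variables}, CRM Monograph Series 1, Amer. Math. Soc., 1992.

\end{thebibliography}

\end{document}
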